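# The spectrum of a random kernel matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the operator norm of a kernel matrix up to universal constants, for every kernel and all independent data. Under an incoherence condition on pairs of sample points, we show that its spectrum is governed by an explicit operator from free probability. No smoothness, inner-product structure, independence of coordinates or relation between dimension and sample size is assumed. For homogeneous models this gives the exact edges, outliers and eigenvector overlaps, and hence the threshold for kernel spectral clustering. We also prove a conjecture of Fernandez and Zhu on sparse random geometric graphs and find the sharp constant.

## 1. Results

### Previous work

Amini and Razaee [1] proved $\|K-\mathbb EK\|\lesssim L\sigma n$ for $L$-Lipschitz kernels and Gaussian-like data of noise level $\sigma$. They deduced sufficient conditions for kernel spectral clustering. Their bound is sharp in the worst case, but it passes through the Frobenius norm and can lose a factor $\sqrt n$. For general kernels, Kaushik, Romberg and Muthukumar [2] gave bounds with logarithmic losses, which Fernandez and Zhu [3] reduced but did not remove.

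Exact results have required special structure. Koltchinskii and Giné [4] treat a fixed kernel and distribution. For inner-product kernels, bulk laws are known [5, 6], and the spectral edge is known for regular kernels and data with independent coordinates [7, 8]. Clustering transitions are known for Gaussian and similar mixtures with $n\asymp d$ [9, 10]. For linear kernels, independence of coordinates can be replaced by concentration of all projections or all quadratic forms [11, 12]. The general theory of intrinsic freeness [13, 14] concerns sums of independent matrices, and a general kernel matrix is not such a sum.

Theorems 1–4 below are, to my knowledge, new.

**Notation.** We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for operator and Hilbert space norms. For a random matrix, $\|H\|_p=(\mathbb E\|H\|^p)^{1/p}$. The principal submatrix on $U\subset[n]$ is $H_U$, and $H_{U\bullet}$ consists of the rows in $U$. Constants $c,C$ are absolute unless subscripted.

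### The norm, for every kernel

Let $X_1,\dots,X_n$ be independent, with arbitrary laws $\mu_i$. Let $K$ be symmetric with zero diagonal and square-integrable entries $K_{ij}=k_{ij}(X_i,X_j)$. Define an operator on $\bigoplus_iL^2(\mu_i)$, and a local norm, by
$$(Tf)_i(x)=\sum_{j\ne i}\int k_{ij}(x,y)f_j(y)\,d\mu_j(y),\qquad R_p(K)=\max_{|U|\le p}\|K_{U\bullet}\|.$$

**Theorem 1.** *For every integer $p\ge\max(2,\log n)$,*
$$c\big(\|T\|+\|R_p(K)\|_p\big)\le\|K\|_p\le C\big(\|T\|+\|R_p(K)\|_p\big).$$

So a kernel matrix is large only if its population operator is large or some $\log n$ of its rows are. The theorem applies to $K-\mathbb EK$ by centering each $k_{ij}$. In the setting of [1], the centered entries have $L^p$ norm $O(L\sigma\sqrt p)$, so $\|R_p\|_p=O(L\sigma p\sqrt n)$. For $p\asymp\log n$, the deviation therefore lies between $c\|T\|$ and $C(\|T\|+L\sigma\sqrt n\log n)$, with $T$ the centered operator.

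A special case is a two-sided form of Rudelson's inequality [15]. For arbitrary independent vectors $x_i$ and the same $p$,
$$\Big\|\sum_ix_ix_i^\top\Big\|_p\asymp\Big\|\sum_i\mathbb Ex_ix_i^\top\Big\|+\Big\|\max_{|U|\le p}\Big\|\sum_{i\in U}x_ix_i^\top\Big\|\,\Big\|_p.\tag{1}$$

### The whole spectrum

Now let the $X_i$ be i.i.d. with law $\mu$. We assume $\mu$ has no atoms, which can be arranged by adding a dummy uniform coordinate. Let $K_{ij}=k(X_i,X_j)$ for $i\neq j$ and $K_{ii}=v(X_i)$, with $k$ symmetric and $k,v$ bounded. Write $k_x=k(x,\cdot)$. For a bounded operator $B$ on $L^2(\mu)$, put
$$Tf(x)=n\langle k_x,f\rangle,\qquad k_2(x,y)=n\langle k_x,k_y\rangle,\qquad\Phi[B](x)=n\langle k_x,Bk_x\rangle .$$
Functions are identified with multiplication operators, and $\varphi(X)$ denotes the vector $(\varphi(X_i))_{i\le n}$.

On $\mathcal F=\bigoplus_{s\ge0}L^2(\mu^{\otimes(s+1)})$, let $v+T$ act in the first variable, and define
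$$(\ell f)(x_0,x_1,\dots)=\sqrt n\,k(x_0,x_1)f(x_1,\dots),\qquad K_{\rm free}=v+T+\ell+\ell^*.$$
Let $M(z)$ be the compression of $(z-K_{\rm free})^{-1}$ to the summand $s=0$. We will see that it solves
$$M=(z-v-\Phi[M]-T)^{-1}.\tag{2}$$

**Theorem 2.** *There is an absolute constant $C$ with the following property. Normalize so that $\|T\|\le1$, $|v|\le1$ and $k_2(x,x)\le1$ for all $x$, and assume $|k|\le n$. Let $0<\delta\le\frac12$ and $q=\delta^{-C}\log n$. Suppose that*
$$\varepsilon:=\|k(X_1,X_2)\|_q+\|k_2(X_1,X_2)\|_q^{1/2}+n^{-1/4}\le\delta^C/q .$$
*Then, with probability at least $1-n^{-10}$,*
$$\operatorname{spec}K\subset\operatorname{spec}K_{\rm free}+[-\delta,\delta].$$
*Moreover, fix $z\in[-1/\delta,1/\delta]$ at distance at least $\delta$ from $\operatorname{spec}K_{\rm free}$, and a unit $\varphi\in L^2(\mu)$ with $|\varphi|\le\varepsilon\sqrt n$. With the same probability,*
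$$\big|n^{-1}\varphi(X)^\top(z-K)^{-1}\varphi(X)-\langle\varphi,M(z)\varphi\rangle\big|\le\delta .$$

The hypothesis says that entries are small and that the rows of two independent points are nearly orthogonal.

### Explicit formulas and the clustering threshold

Consider a sequence of i.i.d. models indexed by $n$, with $v=0$. We say $Y_n\to y$ *rapidly* if $\mathbb P(|Y_n-y|>\epsilon)=O(n^{-D})$ for all $\epsilon,D>0$. Assume:

* **(H0)** $|k|\le n^{O(1)}$, and $\operatorname{spec}T$ converges in Hausdorff distance to a compact set $\Lambda$.
* **(H1)** $k_2(X_1,X_2)\log^2n\to0$ rapidly. For each fixed $b$, $\max_{|U|\le b\log n}\|K_U\|\to0$ rapidly. The latter holds if $k(X_1,X_2)\log n\to0$ rapidly.
* **(H2)** For some finite measure $\tau$ on $\Lambda$ and every $j\ge0$, $\Phi[T^j](X_1)\to\int t^j\,d\tau$ rapidly.

Condition (H2) is a homogeneity condition. If a group preserving $k$ and $\mu$ acts transitively, it only says that $n^{-1}\sum_a\lambda_a^2\delta_{\lambda_a}\to\tau$, where the $\lambda_a$ are the eigenvalues of $T$. Define
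$$\theta(w)=w+\int\frac{d\tau(t)}{w-t},\qquad\mathcal U=\{w\in\mathbb R\setminus\Lambda:\theta'(w)>0\}.$$

**Theorem 3.** *Under (H0)–(H2), the following hold in probability.*

*(a) $\operatorname{spec}K\to\mathbb R\setminus\theta(\mathcal U)$ in Hausdorff distance. In particular, $\lambda_{\max}(K)\to\inf_{w>\max\Lambda}\theta(w)$.*

*(b) Let $\lambda\ne0$ be isolated in $\Lambda$ and the limit of exactly one eigenvalue of $T$, counted with multiplicity. Let $\varphi$ be its unit eigenfunction. Let $\chi$ be a $\pm1$-valued function with $\langle\chi,\varphi\rangle^2\to\gamma$.*

* *If $\theta'(\lambda)>0$, exactly one eigenvalue of $K$ tends to $\theta(\lambda)$. Its unit eigenvector $u$ satisfies*
$$n^{-1}\langle u,\varphi(X)\rangle^2\to\theta'(\lambda),\qquad n^{-1}\langle u,\chi(X)\rangle^2\to\gamma\,\theta'(\lambda).$$
* *If $\theta'(\lambda)\le0$, then $\max_un^{-1}\langle u,\varphi(X)\rangle^2\to0$, the maximum being over all unit eigenvectors of $K$.*

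**Clustering.** Take a two-class mixture whose symmetries act transitively and preserve the partition. The label $\chi$ is then an eigenfunction. Its eigenvalue is $n/2$ times the difference between the within-class and between-class kernel means. In the setting of (b), with $\varphi=\chi$, an eigenvector of $K$ correlates with the labels if and only if
$$\int\frac{d\tau(t)}{(\lambda-t)^2}<1 .$$

**A Bai–Yin theorem.** Let $X_1\in\mathbb R^d$ be any isotropic vector with $|X_1|^2=d$ and $d/n\to\kappa\in(0,\infty)$. Suppose only that $\langle X_1,X_2\rangle\log^2d/d\to0$ rapidly. For $k(x,y)=\langle x,y\rangle/n$, the operator $T$ is a projection, $k_2=k$ and $\tau=\kappa\delta_1$. Restoring the diagonal gives $\|n^{-1}\sum_iX_iX_i^\top\|\to(1+\sqrt\kappa)^2$.

### Random geometric graphs

Let the $X_i$ be uniform on $S^{d-1}$, $d\ge3$. Let $A_{ij}=\mathbf 1\{\langle X_i,X_j\rangle\ge t\}$ for $i\ne j$, let $A_{ii}=0$, and let $p$ be the edge probability. Improving on [16], Fernandez and Zhu [3] proved $\|A-\mathbb EA\|\lesssim\sqrt{np\log n}+npt$. They conjectured that the logarithm can be removed.

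**Theorem 4.** *If $p\le1/3$ and $np\ge\log n$, then $\|A-\mathbb EA\|\le C_D(\sqrt{np}+npt)$ with probability at least $1-n^{-D}$.*

*If $np/\log n\to\infty$ and $p,t\to0$, then, with $\varrho=t\sqrt{np}$,*
$$\|A-\mathbb EA\|=(1+o_{\mathbb P}(1))\sqrt{np}\cdot\begin{cases}2,&\varrho\le1,\\ \varrho+1/\varrho,&\varrho>1.\end{cases}$$

### Method

We regard $K$ as a deterministic operator on random vectors and split it into creation and annihilation parts. Bandeira, Kunisky, Nizić-Nikolac, Pesenti and Wang [17] developed this viewpoint for Gaussian series, and they describe related work. We use the Hoeffding decomposition in place of Hermite polynomials.

Two further ingredients are needed. Lemma 5 discards rare configurations of sample points without a union bound. The exact factorization (8) reaches every spectral gap, including interior ones. The exponential weight is the Combes–Thomas device, and the analysis of $\theta$ follows Biane [18].

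## 2. The kernel matrix in the Hoeffding decomposition

Here the $X_i$ are only independent. Let $\mathcal H=L^2(\mathbb P;\mathbb R^n)$ and $\|f\|_\infty^2=\sum_i\|f_i\|_\infty^2$. Let $P_j$ integrate out $X_j$, let $Q_j=1-P_j$, and write $P_S,Q_S$ for products over $S$. For $i\in V\subset[n]$ put
$$f_{V,i}=Q_{V\setminus i}P_{V^c}f_i,\qquad f_V=(f_{V,i})_{i\in V}.$$
Thus $f_i$ is decomposed in every variable except $X_i$. The vector $f_V$ depends only on $X_V$, and $\|f\|^2=\sum_V\mathbb E|f_V|^2$. The operator $(\mathcal Nf)_i=\sum_{j\ne i}Q_jf_i$ multiplies $f_V$ by its *level* $|V|-1$.

Suppose each entry $H_{ij}$ of a matrix $H$ depends only on $(X_i,X_j)$. Let $\mathcal D[H]$ be the operator with off-diagonal entries $Q_jH_{ij}Q_i$ and diagonal entries $H_{ii}$. Expanding $k_{ij}=(P_j+Q_j)k_{ij}(P_i+Q_i)$ gives
$$K=\mathcal T+\mathcal L+\mathcal L^*+\mathcal D[K],\qquad\mathcal T_{ij}=P_jk_{ij}P_i,\quad\mathcal L_{ij}=Q_jk_{ij}P_i\quad(i\ne j),$$
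where $\mathcal T_{ii}=\mathcal L_{ii}=0$. Since $k_{ij}$ commutes with $P_l$ for $l\ne i,j$, we have
$$\begin{aligned}(\mathcal Tf)_{S\cup i,i}&=\sum_{j\notin S\cup i}P_jk_{ij}f_{S\cup j,j}&&(i\notin S),\\(\mathcal Lf)_{V\cup i,i}&=Q_V\sum_{j\in V}k_{ij}f_{V,j}&&(i\notin V),\\(\mathcal D[H]f)_{V,i}&=Q_{V\setminus i}(H_Vf_V)_i&&(i\in V).\end{aligned}\tag{3}$$
So $\mathcal L$ raises the level by one, while $\mathcal T$ and $\mathcal D[H]$ preserve it. For fixed $S$ and $X_S$, the first line is a compression of $T$. Hence $\|\mathcal T\|\le\|T\|$.

**Lemma 5.** *If $Y_V\ge0$ depends only on $X_V$ and $f$ is bounded, then*
$$\sum_{|V|\le m}\mathbb E\,Y_V|f_V|^2\le4^m\,\|f\|_\infty^2\;\mathbb E\max_{|V|\le m}Y_V .$$

*Proof.* Fix $i$, and let $X'$ be an independent copy of $X$. For $\epsilon\in\{\pm1\}^{[n]\setminus i}$, form $X^\epsilon$ by replacing $X_j$ with $X_j'$ whenever $\epsilon_j=-1$. Let $c_S$ be the Walsh coefficients of $\epsilon\mapsto f_i(X^\epsilon)$. Parseval's identity gives $\sum_Sc_S^2\le\|f_i\|_\infty^2$ almost surely. Also
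$$\mathbb E[c_S\mid X]=\prod_{j\in S}\frac{Q_j}2\prod_{j\notin S\cup i}\frac{1+P_j}2\,f_i,\qquad\text{so}\qquad\mathbb E[c_S\mid X_{S\cup i}]=2^{-|S|}f_{S\cup i,i}.$$
By Jensen's inequality, $\mathbb EY_{S\cup i}f_{S\cup i,i}^2\le4^{|S|}\mathbb EY_{S\cup i}c_S^2$. Sum over $S$ and $i$. ∎

## 3. Proof of Theorem 1

Let $K'_{ij}=k_{ij}(X_i,X'_j)$, with zero diagonal, and let $\Gamma=\mathbb E[K'K'^\top\mid X]$. Put
$$Z_V=\max(\|K_V\|,\|\Gamma_V\|^{1/2}),\qquad Z=\max_{|V|\le m}Z_V .$$
The variable $Z_V$ depends only on $X_V$ and increases with $V$. In the i.i.d. case, $|\Gamma_{ij}|\le|k_2(X_i,X_j)|$.

**Proposition 6.** *For $m\ge2$, $s>0$ and $\Theta\ge2$,*
$$\mathbb P\big(\|K\|>\Theta(\|T\|+3s)\big)\le n\Theta^{1-m}+n^{3/2}2^m\|(Z-s)_+\|_2/s .$$

*Proof.* Let $\Pi_j$ project onto the components with $|V|\le j$. Let $j<m$ and let $f$ be bounded. We claim that each of $\Pi_j\mathcal D[K]f$, $\Pi_j\mathcal Lf$ and $\Pi_j\mathcal L^*f$ has squared norm at most $\sum_{|V|\le j+1}\mathbb EZ_V^2|f_V|^2$.

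For $\mathcal D[K]$ this is immediate from (3). For $\mathcal L$ it follows from (3) and
$$\sum_{i\notin V}P_i\Big(\sum_{l\in V}k_{il}f_{V,l}\Big)^2\le\langle f_V,\Gamma_Vf_V\rangle .$$
For $\mathcal L^*$, the same inequality and Cauchy–Schwarz give
$$|\langle\mathcal Lg,f\rangle|\le\sum_V\mathbb E\Big[Z_V|g_V|\Big(\sum_{i\notin V}P_if_{V\cup i,i}^2\Big)^{1/2}\Big].$$
Take bounded $g=\Pi_jg$ and use $Z_V\le Z_{V\cup i}$. This proves the claim.

Put $\lambda=\|T\|+3s$ and $\zeta=2^m\|(Z-s)_+\|_2$. Since $Z_V\le s+(Z_V-s)_+$, Lemma 5 gives
$$\|\Pi_jKf\|\le\lambda\|\Pi_{j+1}f\|+3\zeta\|f\|_\infty .\tag{4}$$
Let $F=\mathbf 1\{|K|>\Theta\lambda\}$ be the random spectral projection, and put $f^{(j)}=K^{-j}Fe_i$. Then $|f^{(j)}|\le(\Theta\lambda)^{-j}$ and $Kf^{(j)}=f^{(j-1)}$. Applying (4) to $f^{(j)}$ for $j=1,\dots,m-1$ gives
$$\mathbb EF_{ii}\le\|\Pi_1f^{(0)}\|\le\Theta^{1-m}+\frac{3\zeta\sqrt n}{\lambda(\Theta-1)}.$$
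Sum over $i$ and use $\mathbb P(F\ne0)\le\mathbb E\operatorname{tr}F$. ∎

*Proof of Theorem 1.* Write $R=R_p(K)$. Since $R\le\|K\|\le\sqrt nR$, we may assume $0<\|R\|_p<\infty$. Let $I$ be a uniformly random subset of $[n]$.

*Lower bound.* We have $\langle f,Tf\rangle=4\,\mathbb E_I\,\mathbb E\sum_{i\in I,j\notin I}f_i(X_i)K_{ij}f_j(X_j)$. Cauchy–Schwarz and the independence of $X_I$ and $X_{I^c}$ give $\|T\|\le2\|K\|_2$. Together with $R\le\|K\|$, this is the lower bound.

*The mean.* We have $K'=4\mathbb E_I[K'\circ\mathbf 1_{I\times I^c}]$. For fixed $I$, the $I\times I^c$ blocks of $K'$ and $K$ have the same law. Hence $\|R_p(K')\|_p\le4\|R\|_p$.

Take $m=p$. Since $\|\Gamma_V\|\le\mathbb E[R_p(K')^2\mid X]$ for $|V|\le p$, we get $\|Z\|_p\le5\|R\|_p$. With $s=\Theta\|Z\|_p$ we have $\|(Z-s)_+\|_2\le s\Theta^{-p/2}$. As $n\le e^p$, the probability in Proposition 6 is at most $1/n$ for a large absolute $\Theta$. The exceptional event contributes at most $n^{-1/2}\|K\|_2\le\|R\|_2$ to the mean. Thus
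$$\mathbb E\|K\|\le C(\|T\|+\|R\|_p).$$

*The $p$-th moment.* We use the following consequence of [19, Theorem 2]. Let $Y$ be a function of independent variables, and let $Y_i\le Y$ not depend on the $i$-th variable. Then
$$\|(Y-\mathbb EY)_+\|_p^2\le3p\,\Big\|\sum_i(Y-Y_i)^2\Big\|_{p/2}.$$
Let $Y$ be the maximum of $|\langle u,Ku\rangle|$ over $|u|\le1$ with all $u_j^2\le1/(64p)$. Let $Y_i$ be the same maximum with $u_i=0$. For a maximizer $u$, we have $Y-Y_i\le2|u_i(Ku)_i|$. So $\sum_i(Y-Y_i)^2\le\|K\|^2/(16p)$, and
$$\|Y\|_p\le\mathbb E\|K\|+\tfrac12\|K\|_p .$$
Splitting off the $64p$ largest coordinates of a unit vector gives $\|K\|\le Y+2R_{64p}(K)\le Y+16R$. Hence $\|K\|_p\le2\mathbb E\|K\|+32\|R\|_p$. ∎

*Proof of (1).* The lower bound is clear. Let $G$ be the Gram matrix, $K$ its off-diagonal part, and $Y=\max_{|U|\le p}\|G_U\|$. Then $\|G\|\le\|K\|+Y$ and $R_p(K)\le\sqrt{Y\|G\|}+Y$. Also
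$$\langle f,Tf\rangle=\Big|\sum_i\mathbb Ef_ix_i\Big|^2-\sum_i|\mathbb Ef_ix_i|^2,$$
and both terms are at most $\|\sum_i\mathbb Ex_ix_i^\top\|\,\|f\|^2$. Apply Theorem 1 and absorb $\|G\|_p$, which is at most $n\|Y\|_p$. ∎

## 4. A criterion for spectral gaps

From now on the data are i.i.d. Define the matrix $\Gamma[B]_{ij}=n\langle k_{X_i},Bk_{X_j}\rangle$. Its diagonal entries are $\Phi[B](X_i)$.

Let $2\le\alpha\le\beta$ and $m=\lceil\beta\log n\rceil$. An **$(\alpha,\beta)$-certificate at $z\in\mathbb R$** is a pair of real functions $w,a$ with the following two properties.

* We have $|w|\le\alpha$ and $1\le a\le\alpha$, and $M=(w-T)^{-1}$ exists with $\|M\|\le\alpha$.
* Put $\Delta=K+\Gamma[M]+\operatorname{diag}(w(X_i)-z)$. With probability at least $1-e^{-3m}$, all sets $|U|\le m$ satisfy
$$\|\Delta_U\|\le1/\beta,\qquad\Gamma[MaM]_U\preceq(1-1/\alpha)\operatorname{diag}(a(X_i))_{i\in U}.\tag{5}$$

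**Proposition 7.** *For each $D\ge1$ there is $C_D$ such that the following holds. Suppose $|k|,|v|,|z|\le n^D$, and there is an $(\alpha,\beta)$-certificate at $z$ with $\alpha^{C_D}\le\beta\le n^{1/3}$.*

*(a) With probability at least $1-n^{-D}$, $\operatorname{dist}(z,\operatorname{spec}K)>\eta:=(4\alpha)^{-4}$.*

*(b) Let $\|\varphi\|=1$ and $|\varphi|\le n^D$. Suppose that, on the event in the certificate, $(|\varphi|+|TM\varphi|)^2(X_i)\le n/(\beta m)$ for all $i$. Then, with probability at least $1-n^{-D}$,*
$$\big|n^{-1}\varphi(X)^\top(z-K)^{-1}\varphi(X)-\langle\varphi,M\varphi\rangle\big|\le1/\alpha .$$

In the proof, "poly" denotes a quantity at most $n^{CD}$. Taking $C_D$ large ensures that $m/n\le1/(2\alpha)$ and $1/\beta+(m\alpha+2\alpha^3)/n\le2\eta$.

### Proof of (a)

**Step 0: symmetric vectors.** Attach an independent uniform sign to each sample point. This changes neither $K$ nor (5). On functions odd in the sign, $T=0$ and $M=1/w$. Since $T$ is compact and $\mu$ has no atoms, the essential range of $w$ lies in $\operatorname{spec}(w-T)$. So $|1/w|\le\alpha$ almost everywhere, and the certificate persists.

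Call $f\in\mathcal H$ *symmetric* if permuting the sample permutes the coordinates of $f$ in the same way. For an operator $B$ on $L^2(\mu)$, let $\hat B$ apply $B$ to $f_i$ in the variable $X_i$, for each $i$. It commutes with $\mathcal N$. Put $J=1-\mathcal N/n\succeq1/n$.

For symmetric $f$, the $n-1-|S|$ terms in the first line of (3) are equal. Hence
$$\mathcal Tf=(J-1/n)\hat Tf .\tag{6}$$

**Step 1: factorization.** Put $\mathcal A=J(\hat w-\hat T)$ and $\mathcal M=\mathcal A^{-1}=J^{-1}\hat M$. For $f\in\mathcal H$, define the $L^2(\mu)$-valued random variable
$$\xi_V=\sum_{j\in V}f_{V,j}k_{X_j},\qquad\text{so that}\qquad(\mathcal Lf)_{V\cup i,i}=(Q_V\xi_V)(X_i).$$
There are $n-|V|$ choices of $i$, and $J=(n-|V|)/n$ on these components. Therefore
$$\langle\mathcal Lf,\mathcal M\mathcal Lf\rangle=\sum_{|V|<n}n\,\mathbb E\langle Q_V\xi_V,MQ_V\xi_V\rangle .$$

The $j$-th term of $\xi_V$ is already centered in the variables $V\setminus j$. So the Hoeffding decomposition of $\xi_V$ is
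$$\xi_V=Q_V\xi_V+\sum_{j\in V}P_j(f_{V,j}k_{X_j}).$$
Here $P_j(f_{V,j}k_{X_j})=n^{-1}Tf_{V,j}$, with $T$ acting in the $j$-th variable. Distinct Hoeffding components remain orthogonal after applying $M$. Thus, on the components with $|V|<n$,
$$\mathcal L^*\mathcal M\mathcal L=\mathcal D[\Gamma[M]]-n^{-1}\widehat{TMT}.\tag{7}$$

Define $\mathcal E$ by
$$z-K=(1-\mathcal L^*\mathcal M)(\mathcal A-\mathcal L)+\mathcal E .\tag{8}$$
Then $\mathcal E=z-\mathcal T-\mathcal D[K]-\mathcal A-\mathcal L^*\mathcal M\mathcal L$ preserves levels and has norm at most poly. Use (6), (7) and the identity $T+TMT=wMw-w$. On symmetric vectors supported on $|V|<n$, they give
$$\mathcal E=-\mathcal D[\Delta]+n^{-1}\big(\mathcal N\hat w+\hat w\hat M\hat w-\hat w\big).\tag{9}$$

**Step 2: bounds on the factors.** Call $V$ *bad* if $|V|>m$ or if (5) fails for $U=V$, and *good* otherwise. Badness depends only on $X_V$ and passes to supersets. Put
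$$[g]^2=\sum_V\mathbb E\,\mathbf 1\{V\text{ bad}\}|g_V|^2,\qquad\vartheta=1-\frac1{4\alpha}.$$
We claim that, for symmetric $g$,
$$\begin{aligned}\|\mathcal Eg\|&\le2\eta\|g\|+\text{poly}\,[g],\\\|\mathcal Mg\|&\le2\alpha\|g\|+\text{poly}\,[g],\\\|\hat a^{1/2}\mathcal M\mathcal Lg\|&\le\vartheta\|\hat a^{1/2}g\|+\text{poly}\,[g],\\\|\hat a^{-1/2}\mathcal L^*\mathcal Mg\|&\le\vartheta\|\hat a^{-1/2}g\|+\text{poly}\,[g].\end{aligned}\tag{10}$$
The first line follows from (3), (5) and (9). The second holds because $J^{-1}\le2$ on components with $|V|\le m$.

For the others, write $\mathcal L=\mathcal L_0+\mathcal L_1$, by multiplying $\xi_V$ by $\mathbf 1\{V\text{ good}\}$ or $\mathbf 1\{V\text{ bad}\}$ before applying $Q_V$. Since $Q_V$ is a contraction, (5) gives
$$\|\hat a^{1/2}\mathcal M\mathcal L_0g\|^2\le\sum_{|V|\le m}\frac{\mathbb E\,\mathbf 1\{V\text{ good}\}\langle g_V,\Gamma[MaM]_Vg_V\rangle}{1-|V|/n}\le\frac{1-1/\alpha}{1-1/(2\alpha)}\|\hat a^{1/2}g\|^2 .$$
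So $\hat a^{1/2}\mathcal M\mathcal L_0\hat a^{-1/2}$ and its adjoint have norm at most $\vartheta$. Clearly $\|\mathcal L_1g\|\le\text{poly}\,[g]$.

Finally, $\mathcal M$ acts on $g_{V\cup i,i}$ only through $X_i$, so it commutes with $\mathbf 1\{V\text{ bad}\}$. By duality,
$$\|\mathcal L_1^*\mathcal Mg\|^2\le\text{poly}\sum_V\sum_{i\notin V}\mathbb E\,\mathbf 1\{V\text{ bad}\}g_{V\cup i,i}^2\le\text{poly}\,[g]^2 .$$
This proves (10).

**Step 3: a weighted inequality.** Let $r=1-1/(8\alpha)$ and $W=r^{\mathcal N}$. By Lemma 5, every bounded $g$ satisfies
$$[Wg]^2\le(4^me^{-3m}+r^{2m})\|g\|_\infty^2\le2n^{-\beta/(4\alpha)}\|g\|_\infty^2 .$$
Write $\zeta$ for any quantity at most $\text{poly}\cdot n^{-\beta/(8\alpha)}$.

Let $f$ be bounded and symmetric, and put $h=(\mathcal A-\mathcal L)f$. The operators $\mathcal N,\hat T,\mathcal L$ have norm at most poly on $L^\infty$, so $\|h\|_\infty\le\text{poly}\,\|f\|_\infty$. Put $F=Wf$ and $G=Wh$. Since $W\mathcal L=r\mathcal LW$, the definition of $h$ and (8) give
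$$F=\mathcal MG+r\mathcal M\mathcal LF,\qquad G=W(z-K)f-\mathcal EF+r^{-1}\mathcal L^*\mathcal MG .$$
Apply $\hat a^{1/2}$ to the first identity and $\hat a^{-1/2}$ to the second. Use (10), together with $1-\vartheta=1/(4\alpha)$ and $1-\vartheta/r\ge1/(8\alpha)$. We obtain
$$\begin{aligned}\|F\|&\le8\alpha^{5/2}\|G\|+\zeta\|f\|_\infty,\\ \|G\|&\le8\alpha^{3/2}\big(\|W(z-K)f\|+2\eta\|F\|\big)+\zeta\|f\|_\infty .\end{aligned}$$
As $64\alpha^4=1/(4\eta)$, these combine to give
$$\|Wf\|\le(2\eta)^{-1}\|W(z-K)f\|+\zeta\|f\|_\infty .\tag{11}$$

**Step 4: conclusion.** Let $y$ be the vector of attached signs, and let $\Pi=\mathbf 1\{|K-z|\le\eta\}$. The vectors $f^{(j)}=((z-K)/2\eta)^j\Pi y$ are symmetric, and $|f^{(j)}|\le2^{-j}\sqrt n$. Iterating (11) gives $\|Wf^{(0)}\|\le\zeta$. Since $Wy=y$ and the signs are independent of $K$,
$$\mathbb P(\Pi\ne0)\le\mathbb E\operatorname{tr}\Pi=\langle y,Wf^{(0)}\rangle\le\sqrt n\,\zeta\le n^{-D}$$
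when $C_D$ is large. ∎

### Proof of (b)

We apply (a) to rank-one perturbations. Put $y=\varphi(X)$, $s=\langle\varphi,M\varphi\rangle$ and $\psi=\varphi+TM\varphi$. For $u\ne0$ with $|u-s|\ge1/(2\alpha)$, consider the kernel matrix $K^u=K+yy^\top/(nu)$. Keep $w$ and $a$. The Sherman–Morrison formula gives
$$M^u=M+\frac{M\varphi\otimes M\varphi}{u-s},\qquad M^uk^u_x=Mk_x+\frac{\psi(x)M\varphi}{n(u-s)},\qquad\Delta^u=\Delta+\frac{\psi(X)\psi(X)^\top}{n(u-s)}.$$
In particular $\|M^u\|\le\alpha^5$.

On the certificate event, $\sum_{i\in U}\psi(X_i)^2\le n/\beta$ for $|U|\le m$. Hence $\|\Delta^u_U\|\le\alpha^3/\beta$. By the triangle inequality, the second bound in (5) holds for $K^u$ with the constant
$$\big((1-1/\alpha)^{1/2}+2\alpha^{5/2}\beta^{-1/2}\big)^2\le1-\alpha^{-5}.$$
So $(w,a)$ is an $(\alpha^5,\beta/\alpha^3)$-certificate for $K^u$.

Let $N=n^{C'D}$, with $C'$ a large absolute constant. Apply (a), with a larger value of $D$, to $K$ and to all such $u\in N^{-1}(\mathbb Z+\frac12)\cap[-N,N]$. With probability at least $1-n^{-D}/2$, all these matrices have spectrum at distance at least $1/n$ from $z$.

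The variables $\min(\varphi(X_i)^2,n/(\beta m))$ have mean at least $1-n^{2D}e^{-3m}\ge\frac12$. By Chernoff's bound, $|y|^2\ge n/4$ except with probability $e^{-\beta m/16}$.

On these events, $\hat s=n^{-1}y^\top(z-K)^{-1}y$ satisfies $|\hat s|\le\text{poly}$. Suppose $|\hat s-s|>1/\alpha$. Then one of our grid points has $|u-\hat s|\le1/N$. Put
$$b=n(u-\hat s)/|y|^2,\qquad f=(z-K)^{-1}y+by .$$
Then $|b|\le4/N$ and $(z-K^u)f=b(z-K)y$, while $|f|\ge(\|z-K\|^{-1}-|b|)|y|$. For large $C'$, this puts an eigenvalue of $K^u$ at distance less than $1/n$ from $z$, a contradiction. ∎

## 5. Proofs of Theorems 2 and 3

The kernel $k_2$ controls the off-diagonal entries of every $\Gamma[B]$.

**Lemma 8.** *Let $b>0$ and $\pi_b=2\big(\mathbb E(|k_2(X_1,X_2)|-b)_+/b\big)^{1/2}$. For each $g\in L^2(\mu)$ and each bounded $B$, each of the inequalities*
$$|Tg(X_1)|^2\le2nb\|g\|^2,\qquad|\Gamma[B]_{12}|^2\le2b\|B\|^2k_2(X_2,X_2)$$
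*fails with probability at most $\pi_b$.*

*Proof.* Let $\|g\|=1$ and $S=\{Tg>\sqrt{2nb}\}$. Then
$$2nb\,\mu(S)^2\le\|T\mathbf 1_S\|^2=n\iint_{S\times S}k_2\le nb\,\mu(S)^2+n\,\mathbb E(|k_2|-b)_+ .$$
So $\mu(S)\le\pi_b/2$, and the same holds for $-g$. For the second inequality, condition on $X_2$ and take $g=Bk_{X_2}$. ∎

### Proof of Theorem 2

The sum of the summands $s\ge1$ of $\mathcal F$ is $\mathcal F\otimes L^2(\mu)$, with the last variable as second factor. The compression of $K_{\rm free}$ to this subspace is $K_{\rm free}\otimes1$. The Schur complement formula therefore gives (2) for all $z\notin\operatorname{spec}K_{\rm free}$.

By Markov's inequality, with probability at least $1-2n^2e^{-q}$, all pairs $i\ne j$ have $|K_{ij}|\le e\varepsilon$ and $|k_2(X_i,X_j)|\le e\varepsilon^2$. Apply Proposition 6 to the off-diagonal part of $K$, with $m=\lceil\log n\rceil+1$ and $s=2$. It gives $\|K\|\le C_0$ with probability at least $1-n^{-11}$, for an absolute $C_0\ge1$.

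Fix a real $z$ with $|z|\le C_0/\delta$, at distance at least $\delta$ from $\operatorname{spec}K_{\rm free}$. Then $\|M\|\le1/\delta$ and $0\preceq-M'(z)\preceq\delta^{-2}$. Put
$$w=z-v-\Phi[M],\qquad a=1+\Phi[-M'(z)].$$
Differentiating (2) gives $-M'=MaM$. Hence $\Phi[MaM]=a-1$ and $1\le a\le1+\delta^{-2}$.

Take $\alpha=\delta^{-C_1}$, with $C_1$ absolute and large enough that $|w|,\|M\|,2a\le\alpha$. Take $\beta=\alpha^{C_D}$ with $D=20$. The diagonal of $\Delta$ vanishes, and $\Phi[MaM]\le(1-2/\alpha)a$.

Apply Lemma 8 with $b=e\varepsilon^2$, so that $\pi_b\le2e^{-q/2}$. Outside an event of probability $O(n^2e^{-q/2})$, the off-diagonal entries of $\Delta$ and $\Gamma[MaM]$ are $O(\alpha^3\varepsilon)$, and $|TM\varphi(X_i)|=O(\alpha\varepsilon\sqrt n)$ for all $i$.

An $m\times m$ matrix has norm at most $m$ times its largest entry. So, if the constant $C$ in the theorem is large enough, all hypotheses of Proposition 7 hold. Part (b) gives the resolvent estimate. Part (a), applied to an $\eta$-net of these $z$ with at most $n$ points, gives the spectral inclusion. ∎

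### Proof of Theorem 3

By (H2), $k_2(X_1,X_1)\to\tau(\mathbb R)$ rapidly. With (H1) and Proposition 6, this shows that $\|K\|$ is bounded by a constant with probability tending to one.

Lemma 8 and (H0)–(H2) show that, for bounded sequences $B$ and $g$,
$$\Gamma[B]_{12}\log n\to0\quad\text{and}\quad n^{-1}|Tg(X_1)|^2\log^2n\to0\quad\text{rapidly}.\tag{12}$$
Call a sequence of unit functions *admissible* if it is bounded by $n^{O(1)}$ and $n^{-1}\varphi(X_1)^2\log^2n\to0$ rapidly. Labels $\chi$ are admissible. By (12), so are eigenfunctions whose eigenvalues stay away from zero. An attached random sign is an admissible eigenfunction with eigenvalue $0$.

**No other eigenvalues.** Fix $w\in\mathcal U$. Put $z=\theta(w)$, $M=(w-T)^{-1}$ and $a=1$. Polynomial approximation near $\Lambda$ and (H2) give
$$\Phi[M](X_1)\to z-w,\qquad\Phi[M^2](X_1)\to1-\theta'(w)<1,$$
both rapidly. By (H1) and (12), $(w,1)$ is an $(\alpha,\beta)$-certificate for every large fixed $\alpha$, every fixed $\beta\ge\alpha$, and all large $n$. By Proposition 7(a), each compact subset of the open set $\theta(\mathcal U)$ contains no eigenvalue, with probability tending to one.

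**Spectral measures.** Let $\varphi$ be admissible, and suppose its spectral measure for $T$ converges to $\varpi$. By Proposition 7(b),
$$n^{-1}\varphi(X)^\top(\theta(w)-K)^{-1}\varphi(X)\to\int\frac{d\varpi(t)}{w-t}\qquad\text{for all large real }w .$$
So the spectral measure of $\varphi(X)/\sqrt n$ for $K$ converges weakly, in probability, to a deterministic probability measure. When $\varpi=\delta_\lambda$, call the limit $\nu_\lambda$. This defines $\nu_\lambda$ for every $\lambda\in\Lambda$.

Define $\omega$ by $1/\omega(z)=\int(z-x)^{-1}d\nu_0(x)$. It preserves the upper and lower half-planes. By analytic continuation, for $z\notin\mathbb R$ we have $\theta(\omega(z))=z$, and the limit measure above has Stieltjes transform
$$\int\frac{d\varpi(t)}{\omega(z)-t}.\tag{13}$$
Taking imaginary parts in $\theta(\omega(z))=z$ shows that $\omega(z)$ lies in
$$\mathcal W=\Big\{w\in\mathbb C\setminus\operatorname{supp}\tau:\int|w-t|^{-2}d\tau(t)<1\Big\}.$$
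By Cauchy–Schwarz, $|\theta(w)-w|\le\tau(\mathbb R)^{1/2}$ on $\mathcal W$. Also by Cauchy–Schwarz, $\theta$ is injective on $\mathcal W$, since
$$\frac{\theta(w_1)-\theta(w_2)}{w_1-w_2}=1-\int\frac{d\tau(t)}{(w_1-t)(w_2-t)}\ne0 .$$

**Part (a).** Every point of every $\operatorname{supp}\nu_\lambda$ is a limit of eigenvalues. Suppose a neighbourhood of $x\in\mathbb R$ avoids all these supports. It remains to show that $x\in\theta(\mathcal U)$.

Near $x$, the function $\omega$ is meromorphic and bounded, hence analytic, and it is real on the real line. By (13), $|\omega(z)-\lambda|\ge\operatorname{dist}(z,\operatorname{supp}\nu_\lambda)$, so $\omega(x)\notin\Lambda$. We have $\theta'(\omega(x))\ge0$, because $\omega(x)$ is a limit of points of $\mathcal W$. Also $\theta'(\omega(x))\omega'(x)=1$. So $\omega(x)\in\mathcal U$, as required.

For the largest eigenvalue, let $x_*=\inf_{w>\max\Lambda}\theta(w)$. By convexity, $\theta$ maps the rightmost component of $\mathcal U$ onto $(x_*,\infty)$. Since $\theta$ is open and injective on $\mathcal U$, we have $x_*\notin\theta(\mathcal U)$.

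**Part (b).** Let $\lambda_n\to\lambda$ be the eigenvalue, and put $\tilde k=k-\lambda_n\varphi\otimes\varphi/n$. This changes $k_2$ by $\lambda_n^2\varphi\otimes\varphi/n$ and $\Phi[T^j]$ by $\lambda_n^{j+2}\varphi^2/n$. By admissibility, $\tilde k$ satisfies (H0)–(H2), with the same $\tau$ and with $\Lambda\setminus\{\lambda\}$ in place of $\Lambda$. In particular $\lambda\notin\operatorname{supp}\tau$.

Suppose $\theta'(\lambda)>0$. By (a), $\tilde K$ has no eigenvalue near $\theta(\lambda)$. The difference $K-\tilde K$ is a rank-one matrix plus a diagonal matrix of norm $o_{\mathbb P}(1)$. So $K$ has at most one eigenvalue near $\theta(\lambda)$.

By injectivity, $\omega$ agrees near $\theta(\lambda)$ with the local inverse of $\theta$ at $\lambda$. Hence (13) has a simple pole at $\theta(\lambda)$, with residue $\varpi(\{\lambda\})\theta'(\lambda)$. Applying this to $\varphi$ gives the existence of the eigenvalue and the first overlap. Applying it to $\chi$, along subsequences where its spectral measure converges, gives the second.

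Conversely, suppose $\nu_\lambda$ has an atom of mass $b>0$ at $x$. As $z\to x$ vertically, $(z-x)/(\omega(z)-\lambda)\to b$. So $\omega(z)\to\lambda$, $x=\theta(\lambda)$ and $b=\theta'(\lambda)$. If $\theta'(\lambda)\le0$, then $\nu_\lambda$ therefore has no atoms. Weak convergence then forces the largest atom of the empirical spectral measure to vanish. ∎

## 6. Proof of Theorem 4

Fix a large $b$, and let $t_0$ be small in terms of $b$. We may assume $n$ is large. If $t\ge t_0$, Chernoff's bound on the degrees gives $\|A-\mathbb EA\|\le C_Dnp\le C_Dnpt/t_0$ with the required probability.

So assume $t<t_0$. Put
$$S=\sqrt{np}+npt,\qquad k(x,y)=\frac{\mathbf 1\{\langle x,y\rangle\ge t\}-p}S,\qquad K=\frac{A-\mathbb EA}S .$$

**Caps.** The variable $\xi=\langle X_1,X_2\rangle$ has density $c_d(1-u^2)^{(d-3)/2}$ with $c_d\asymp\sqrt d$. It satisfies $\mathbb P(\xi\ge u)\le e^{-du^2/2}$ for $u\geq0$. Since $p\le1/3$, we get $t\ge c/\sqrt d$, so $d$ is large. Integrating the density over $[t,t+d^{-1/2}]$ shows that, for small $p$,
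$$0.9\log(1/p)\le dt^2/2\le\log(1/p).\tag{14}$$
Given $\xi\ge t$, the variable $\xi^2-t^2$ is stochastically dominated by an exponential variable of mean $2/(d-3)$, because the ratio of their densities is decreasing. So $\mathbb E[\xi^2\mid\xi\ge t]\le t^2+3/d$.

**The operator $T$.** Let $G_l$ be the Gegenbauer polynomials, normalized by $G_l(1)=1$. Laplace's formula states that $G_l(u)=\mathbb E(u+i\sqrt{1-u^2}\,\xi')^l$, where $\xi'$ is a coordinate of a uniform point of $S^{d-2}$. Hence $G_1(u)=u$, and $|G_l(u)|\le u^2+1/(d-1)$ for $l\ge2$.

By the Funk–Hecke formula, $T$ vanishes on constants and has eigenvalue $\lambda_l=(np/S)\,\mathbb E[G_l(\xi)\mid\xi\ge t]$ on harmonics of degree $l\ge1$. Thus
$$\frac{npt}S\le\lambda_1\le\frac{np}S\sqrt{t^2+3/d}\le C,\qquad\sup_{l\ge2}|\lambda_l|\le Ct .\tag{15}$$
By the addition formula, $k_2(x,y)$ is a nonnegative combination of the $G_l(\langle x,y\rangle)$, $l\ge1$. The total weight is $k_2(x,x)=np(1-p)/S^2\le1$. Therefore
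$$|k_2(x,y)|\le(np/S^2)(|\langle x,y\rangle|+2/d).\tag{16}$$

**Incoherence.** We claim that, with probability at least $1-n^{-b}$,
$$\max_{i\ne j}|k_2(X_i,X_j)|\le n^{-1/10},\qquad\max_{|U|\le b\log n}\|K_U\|\le C_b\sqrt{\frac{\log n}{np}} .\tag{17}$$

First let $p\ge n^{-1/2}$. Then $|k|\le n^{-1/4}$, so $\|K_U\|\le bn^{-1/4}\log n$. In this case we use that bound in place of the second inequality in (17). Also $np/S^2\le1/(t\sqrt{np})\le C\sqrt d\,n^{-1/4}$. With the required probability, all pairs have $|\langle X_i,X_j\rangle|\le\log n/\sqrt d$. Then (16) gives the first inequality.

Now let $p<n^{-1/2}$. By (14), $d\ge0.9\,t^{-2}\log n$. Write $X_i=g_i/|g_i|$ with $g_i$ standard Gaussian. Outside an event of probability $3n^2e^{-d/16}\le n^{-b}/2$, we have $|g_i|^2\ge d/2$ and $|\langle X_i,X_j\rangle|\le\frac12$ for all $i\ne j$.

On this event, the intersection of the caps at $X_i$ and $X_j$ lies in a cap with threshold $2t/\sqrt3$. By (14), its measure is at most $p^{1.2}$. So $|k_2(X_i,X_j)|\le p^{0.2}\le n^{-1/10}$.

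Let $H$ be a fixed symmetric matrix with zero diagonal and $\|H\|_F\le1$. The Hanson–Wright inequality gives $\sum_{i,j}H_{ij}\langle g_i,g_j\rangle\le C(\sqrt{du}+u)$ with probability at least $1-e^{-u}$. Take $u=C_b\log^2n$. Take a union bound over the sets $|U|\le b\log n$ and over $\frac12$-nets, of size at most $5^{|U|^2}$, of such matrices supported on $U$. For all these $U$ we obtain
$$t\|A_U\|_F\le\Big(\sum_{i\ne j\in U}\langle X_i,X_j\rangle^2\Big)^{1/2}\le C_b\Big(\frac{\log n}{\sqrt d}+\frac{\log^2n}d\Big)\le C_b\big(t\sqrt{\log n}+t^2\log n\big).$$
Since $p|U|\le1$ and $np\ge\log n$, dividing by $tS$ proves (17).

**The upper bound.** Take $b=2D+10$ and $m=\lceil\log n\rceil+1$. In both ranges of $p$, we have $Z\le C_b$ with probability at least $1-n^{-b}$, and $Z\le n$ always. Proposition 6 with $s=C_b$ and $\Theta=e^{D+2}$, together with (15), gives $\|K\|\le C_D$ with probability at least $1-n^{-D}$.

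**The sharp constant.** Pass to a subsequence along which $(1+\varrho)^{-1}\to\sigma\in[0,1]$. Since $t\to0$ and $np/\log n\to\infty$, the incoherence bounds hold for every $b$ and give (H1). By (14), $dt^2\to\infty$. So (15) gives (H0) with $\Lambda=\{0,1-\sigma\}$.

The measure $n^{-1}\sum_a\lambda_a^2\delta_{\lambda_a}$ has total mass $k_2(x,x)\to\sigma^2$. The degree-one harmonics carry mass $d\lambda_1^2/n=O(p\log(1/p))\to0$. By rotation invariance, (H2) holds with $\tau=\sigma^2\delta_0$, and so $\theta(w)=w+\sigma^2/w$.

By Theorem 3(a), $\operatorname{spec}K$ converges to $[-2\sigma,2\sigma]$, together with the point $\theta(1-\sigma)$ when $1-\sigma>\sigma$. Multiplying by $S=(1+\varrho)\sqrt{np}$ gives the stated formula. ∎

## References

1. A. A. Amini, Z. S. Razaee. Concentration of kernel matrices with application to kernel spectral clustering. arXiv:1909.03347.
2. C. Kaushik, J. Romberg, V. Muthukumar. A general technique for approximating high-dimensional empirical kernel matrices. arXiv:2511.03892.
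3. M. Fernandez V, Y. Zhu. Spectral concentration and recovery in sparse high-dimensional random geometric graphs. arXiv:2607.14304.
4. V. Koltchinskii, E. Giné. Random matrix approximation of spectra of integral operators. *Bernoulli*, 2000.
5. X. Cheng, A. Singer. The spectrum of random inner-product kernel matrices. *Random Matrices Theory Appl.*, 2013.
6. S. Dubova, Y. M. Lu, B. McKenna, H.-T. Yau. Universality for the global spectrum of random inner-product kernel matrices in the polynomial regime. arXiv:2310.18280.
7. Z. Fan, A. Montanari. The spectral norm of random inner-product kernel matrices. *Probab. Theory Related Fields*, 2019.
8. D. Kogan, S. Nandy, J. Huang. Extremal eigenvalues of random kernel matrices with polynomial scaling. arXiv:2410.17515.
9. R. Couillet, F. Benaych-Georges. Kernel spectral clustering of large dimensional data. arXiv:1510.03547.
10. Z. Liao, R. Couillet, M. W. Mahoney. Sparse quantized spectral clustering. arXiv:2010.01376.
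11. D. Chafaï, K. Tikhomirov. On the convergence of the extremal eigenvalues of empirical covariance matrices with dependence. *Probab. Theory Related Fields*, 2018.
12. Z. Fan, R. Ma, E. Paquette, Z. Wang. Anisotropic local law for non-separable sample covariance matrices. arXiv:2602.17960.
13. A. S. Bandeira, M. T. Boedihardjo, R. van Handel. Matrix concentration inequalities and free probability. *Invent. Math.*, 2023.
14. T. Brailovskaya, R. van Handel. Universality and sharp matrix concentration inequalities. *Geom. Funct. Anal.*, 2024.
15. M. Rudelson. Random vectors in the isotropic position. *J. Funct. Anal.*, 1999.
16. S. Liu, S. Mohanty, T. Schramm, E. Yang. Local and global expansion in random geometric graphs. *STOC*, 2023.
17. A. S. Bandeira, D. Kunisky, P. Nizić-Nikolac, L. Pesenti, R. Wang. Matrix concentration and equivalent operators on Fock spaces. arXiv:2610.01982.
18. P. Biane. On the free convolution with a semi-circular distribution. *Indiana Univ. Math. J.*, 1997.
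19. S. Boucheron, O. Bousquet, G. Lugosi, P. Massart. Moment inequalities for functions of independent random variables. *Ann. Probab.*, 2005.
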